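\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{subsection}

\newcommand{\FF}{\mathbb F}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\an}{_{\mathrm{an}}}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}

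\title[Small tori and Cartan subalgebras]{Small tori in restricted Lie algebras and the existence of Cartan subalgebras over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite-dimensional Lie algebra over a field has a Cartan subalgebra. The question had remained open for finite fields of characteristic $2$ and $3$. Our proof treats all finite fields at once and uses no classification of simple Lie algebras. It shows that each maximal torus of minimal dimension in a $p$--envelope normalizes a Cartan subalgebra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A Cartan subalgebra of a finite-dimensional Lie algebra $L$ over a field $K$ is a nilpotent subalgebra equal to its own normalizer. For infinite $K$ one obtains such a subalgebra from any regular element. For finite $K$ this method breaks down, and existence has been a long-standing problem. In this paper we solve it.

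Barnes \cite{Ba} proved existence when $|K|\ge\dim L$. It is also known over any field for restricted and for solvable Lie algebras \cite{W1,W2}; for algorithms see \cite{GIR}. Wilson \cite{Wi} characterized the tori of a $p$--envelope whose centralizers in $L$ are Cartan subalgebras, and Siciliano \cite{Si} showed that a minimal counterexample is semisimple. Recently, Durante and Siciliano \cite{DS} settled all finite fields of characteristic $p>3$. Their proof rests on the classification of simple Lie algebras, which is not available for $p=2,3$.

Call a maximal torus of a restricted Lie algebra \emph{small} if it has the least dimension among all maximal tori. For a finite field $K$ of any characteristic we prove:
\begin{enumerate}
\item\label{in1} Every small torus in a $p$--envelope of a Lie $K$--algebra $L$ normalizes a Cartan subalgebra of $L$ (\ref{main}). In particular, Cartan subalgebras exist over every field (\ref{all}).
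\item\label{in2} If $U$ is a small torus of a restricted Lie $K$--algebra $G$ and the centralizer of $U$ in $[G,G]$ consists of $p$--nilpotent elements, then $G$ is solvable (\ref{small}).
\item\label{in3} Every non-solvable restricted Lie $K$--algebra has a non-zero toral element (\ref{toral}).
\end{enumerate}
Statement \eqref{in1} follows quickly from \eqref{in2}. The proof of \eqref{in2} uses \eqref{in3} and the following result over an algebraically closed field.
\begin{enumerate}\setcounter{enumi}{3}
\item\label{in4} Let $S$ be a simple Lie algebra and $U$ a maximal torus of its minimal $p$--envelope. If the centralizer of $U$ in $S$ acts nilpotently on $S$, then no torus has larger dimension than $U$, and all tori of that dimension share this property of $U$ (\ref{generic}).
\end{enumerate}
The passages from one torus to another that occur below are instances of the toral switching of Winter, Wilson and Premet, see \cite{W1,P1} and \cite[\S2.1]{PS}.

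\smallskip
\emph{Organization of the paper.} After some preliminaries in \S\ref{s1}, we study maximal tori with nil centralizer in \S\ref{s2} and prove \eqref{in4}. In \S\ref{s3} we consider solvable maximal subalgebras and obtain \eqref{in3}. The proof of \eqref{in2} occupies \S\ref{s4}, and \S\ref{s5} contains the application to Cartan subalgebras.

\smallskip
\emph{Notation.} Lie algebras are finite-dimensional. Except in \ref{all}, the base field $K$ is perfect of characteristic $p>0$, with algebraic closure $k$, and $\bar V=V\otimes_Kk$. In a restricted Lie algebra we write $x^p$ for the $p$--map and $x_s$ for the semisimple part of $x$. The restricted subalgebras generated by a subalgebra $H$ and by an element $x$ are $H_p$ and $\gen x$. For simple $S$ we form $S_p$ inside $\Der S$. An element $t$ is \emph{toral} if $t^p=t$, and a subalgebra is \emph{nil} if all its elements are $p$--nilpotent. For a torus $T$ and a restricted $T$--module $V$, we denote by $V^T$ the subspace killed by $T$; thus $V=V^T\oplus TV$.

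\section{Tori in restricted Lie algebras}\label{s1}

This section collects known facts and three elementary lemmas. Throughout, $G$ is a restricted Lie $K$--algebra.

\subsection{Basic notions, review}\label{rev}
General references are \cite[Ch.~1, 2]{SF} and \cite{W1}.
\begin{enumerate}[label={\rm(\alph*)},wide]
\item (\emph{Jacobson's formula}) The difference $(x+y)^p-x^p-y^p$ is a combination of commutators of length $p$ in $x$ and $y$. Its part linear in $y$ is $(\ad x)^{p-1}y$. For a subalgebra $H$ we have $[H_p,H_p]=[H,H]$, and $H_p$ is spanned by the iterated $p$th powers of a basis of $H$.
\item (\emph{Engel--Jacobson}) If $H$ is spanned by a set of $p$--nilpotent elements closed under brackets, then $H_p$ is nil. A nil subalgebra kills a non-zero vector in each non-zero restricted module.
\item (\emph{Tori}) For a torus $T$, the torus $\bar T$ is spanned by toral elements and is generated by one element. The linear forms $\ga$ on $\bar T$ with $\ga(x^p)=\ga(x)^p$ form an $\FF_p$--space $\Gamma(T)$ of dimension $\dim T$, which contains all weights. Its Galois stable subspaces are the annihilators of the subtori of $T$.
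\item (\emph{Maximal tori}) A torus $U$ is maximal if and only if $G^U/U$ is nil. Then $G^U$ is nilpotent, $\bar U$ is maximal in $\bar G$, and the image of $U$ in any quotient is maximal. Every weight vector of $\bar G$ has its semisimple part in $\bar U$. Hence, by (b), if $U$ normalizes a restricted subalgebra $J$, then $U\cap J$ is a maximal torus of $J$. A nilpotent restricted Lie algebra has a unique maximal torus, and this torus is central.
\item (\emph{Finite fields}) If $K$ is finite and a quotient of $G$ has a non-zero toral element, then so does $G$. Indeed, if $x$ is a preimage, the additive map $y\mapsto y^p-y$ is not surjective on the finite group $\gen x$, hence not injective.
\end{enumerate}

\begin{lem}\label{add}
Let $U$ be a small torus of $G$ and $J$ a restricted ideal. Then $U\cap J$ is small in $J$ and the image of $U$ is small in $G/J$. For a subtorus $T\subset U$, the torus $U/T$ is small in $G^T/T$.
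\end{lem}

\begin{proof}
Let $T_1\subset J$ and $T_2\subset G/J$ be maximal tori. Since $G=G^{T_1}+J$, a maximal torus of the preimage of $T_2$ in $G^{T_1}$ meets $J$ in $T_1$ and maps onto $T_2$. It is therefore maximal in $G$, of dimension $\dim T_1+\dim T_2$. This gives the first claim. The second holds because the maximal tori of $G^T$ are the maximal tori of $G$ containing $T$.
\end{proof}

\begin{lem}\label{top}
Let $L\subset G$ be a solvable subalgebra and $U\subset L_p$ a torus for which $L^U$ is nil. Then $U=0$.
\end{lem}

\begin{proof}
We have $[U,L]\subset[L,L]$, so $L=L^U+[L,L]$ and $L_p/[L,L]_p$ is nil. Hence $U\subset[L,L]_p$. Now continue down the derived series.
\end{proof}

\begin{lem}\label{local}
Suppose that $G$ has trivial centre, and let $M\ne0$ be a maximal restricted subalgebra which is solvable and has no non-zero nil ideal. Then $M$ is the centralizer of a non-zero semisimple $z\in M$, and $M$ does not contain the centralizer of any of its nil subalgebras.
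\end{lem}

\begin{proof}
A non-zero abelian ideal of $M$ contains an element $a$ which is not $p$--nilpotent. As $a^p$ is central in $M$, so is $z=a_s$, and $M$ is the centralizer of $z$ by maximality. A nil subalgebra of $M$ kills a non-zero vector of the complement $[z,G]$ of $M$.
\end{proof}

\section{Maximal tori with nil centralizer}\label{s2}

In this section $K=k$ is algebraically closed. Our aim is Theorem~\ref{generic}. It comes from an identity for semisimple parts of root vectors (\ref{star}) and a vanishing result for certain cocycles (\ref{cocycle}).

\subsection{Nil triples and linked pairs}\label{triple}
A \emph{nil triple} $(G,U,L)$ consists of a restricted Lie algebra $G$, a maximal torus $U$ and an ideal $L\supset[G,G]$ for which $L^U$ is nil. We write $L=\bigoplus_{\al\in\Gamma(U)}L_\al$ for the weight decomposition and put $L(\al)=\sum_{j\in\FF_p}L_{j\al}$.

Since $[G^U,G^U]\subset L_0$ is nil, the $p$--nilpotent elements of $G^U$ form an ideal $\n\supset L_0$, and $G^U=U\oplus\n$. For $x\in L_\al$ we put
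\[ \si(x)=x_s\in\ker\al\subset U. \]
Then $\si(x)^p$ is the $U$--component of $x^p\in G^U$. By Jacobson's formula, $\si$ is therefore linear on each $L_\al$. The operator $\ad x$ is invertible on the sum of the $L_\be$ with $\be(\si x)\ne0$, and nilpotent on the sum of the others. In particular, $L(\al)$ is nilpotent.

We call $x\in L_\al$ and $y\in L_\be$ \emph{linked} if $\be(\si x)\,\al(\si y)\ne0$. In this case $(\ad x)^{p^e}y\in k^\times y$ and $(\ad y)^{p^e}x\in k^\times x$ for large $e$. So \emph{a linked pair generates a perfect subalgebra}.

We say that $L$ is \emph{$U$--simple} if $L$ is not abelian, $U$ acts faithfully on $L$, and $0$ and $L$ are the only $U$--stable ideals of $L$. Then, for $0\ne u\in U$, the $L_\mu$ with $\mu(u)\ne0$ generate a non-zero ideal, hence all of $L$. Therefore
\begin{equation}\label{genr}
L_\de=\textstyle\sum_{\mu(u)\ne0}\,[L_\mu,L_{\de-\mu}]\qquad\text{if }\de(u)=0.
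\end{equation}

\begin{lem}\label{star}
Let $(G,U,L)$ be a nil triple, let $\al,\be$ be linearly independent, and let $x\in L_\al$, $y\in L_\be$. Then
\begin{equation}\label{star1}
\al(\si[x,y])=\be(\si x)\,\al(\si y).
\end{equation}
\end{lem}

\begin{proof}
We work in $G[[X]]$. Let $\mathcal L$ be the subalgebra of all series $\sum_jX^jz_j$ with $z_j\in L_{j\al}$ for $p\nmid j$ and $z_j\in\n$ for $p\mid j$. It is a $k[[X^p]]$--module which commutes with $\ker\al$.

Choose a toral $u\in U$ with $\al(u)=1$ and $\be(u)=0$. Since $(u+Xx)^p=u+Xx+(Xx)^p$, the element $u'=u+\sum_{i\ge0}(Xx)^{p^i}$ is toral. It centralizes
\[ y'=\big(1-(\ad u')^{p-1}\big)y=\textstyle\sum_jX^jy_j, \]
where $y_j\in L_{\be+j\al}$, $y_0=y$ and $y_1=-[x,y]$. Modulo $\mathcal L$ we have
\[ y'^p\equiv\tau:=\textstyle\sum_jX^{pj}\si(y_j)^p,\qquad u'\equiv\tau':=u+\sum_{i\ge1}X^{p^i}\si(x)^{p^i}. \]
Hence $y'^p-\al(\tau)u'=\rho+l$ with $l\in\mathcal L$ and $\rho=\tau-\al(\tau)\tau'\in(\ker\al)[[X^p]]$. This element centralizes $y'$.

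The algebra $\ker\al+\n+L(\al)$ is nil modulo $\ker\al$, so $l^{p^e}\in(\ker\al)[[X]]$ for some $e$. We may assume $y\ne0$, and then obtain
\begin{equation}\label{star2}
\be(\rho)^{p^e}+\be(l^{p^e})=0.
\end{equation}
By Jacobson's formula and induction on $i$, the power $l^{p^i}$ is congruent modulo $\mathcal L$ to a series $\sum X^ma_m$ with $a_m\in\ker\al$ in which no exponent $m$ is divisible by $p^{i+1}$. Comparing coefficients of $X^{p^{e+1}}$ in \eqref{star2}, we see that the coefficient of $X^p$ in $\be(\rho)$ vanishes. This says $-\be(\si[x,y])=\al(\si y)\be(\si x)$, which is \eqref{star1} because $\al+\be$ kills $\si[x,y]$.
\end{proof}

We record two consequences. Let $\al\ne0$, $\de\in\FF_p\al$ and $\mu\notin\FF_p\al$, and let $v\in L_\mu$, $w\in L_{\de-\mu}$. Then
\begin{align}
\mu(\si[v,w])&=\de(\si v)\,\de(\si w),\label{star3}\\
\mu(\si[a,[v,w]])&=0\qquad(a\in L_{i\al},\ i\ne0).\label{star4}
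\end{align}
Equation \eqref{star3} is trivial for $\de=0$ and is \eqref{star1} otherwise. For \eqref{star4}, apply \eqref{star3} to $[[a,v],w]$ and to $[v,[a,w]]$. The two terms cancel, since $\al(\si[a,v])=\mu(\si a)\al(\si v)$ and $\al(\si[a,w])=-\mu(\si a)\al(\si w)$.

\begin{prop}\label{cocycle}
Let $(G,U,L)$ be a nil triple with $U$--simple $L$. Let $\al\ne0$ and $\de\in\FF_p\al$, and let $c\colon L_\de\to\ker\al$ be a linear map satisfying
\begin{enumerate}[label={\rm(\roman*)}]
\item\label{c1} $\mu\big(c\,[L_\mu,L_{\de-\mu}]\big)=0$ for all $\mu\notin\FF_p\al$;
\item\label{c2} for each $y\in L_\de$, the ideal of $L(\al)$ generated by $y$ contains a weight vector $y'$ with $c(y)=\si(y')$.
\end{enumerate}
Then $c=0$.
\end{prop}

\begin{proof}
Assume $C=c(L_\de)\ne0$ and put $C_\mu=c\,[L_\mu,L_{\de-\mu}]$. By \eqref{genr}, applied to a non-zero element of $C$, there is a $\mu$ with $\mu(C)\ne0$ and $C_\mu\ne0$. Applying \eqref{genr} to a non-zero element of $C_\mu$, we find a $\nu$ with
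\[ \nu(C_\mu)\ne0\quad\text{and}\quad\mu(C_\nu)\ne0. \]
By \ref{c1}, the classes of $\mu$ and $\nu$ span a plane $\Pi$ in $\Gamma(U)/\FF_p\al$. We fix a non-zero alternating form $\la\wedge\la'$ on $\Pi$. For $\la\in\Pi$ let $P_\la$ be the sum of the weight spaces in the class $\la$; thus $P_0=L(\al)$. Each $[P_\la,P_{-\la}]$ is an ideal of $P_0$. By \ref{c2}, $[P_\mu,P_{-\mu}]$ contains an element acting invertibly on all $P_\la$ with $\la\notin\FF_p\mu$. Hence
\begin{equation}\label{co1}
P_\la=[P_\mu,P_{\la-\mu}]+[P_{-\mu},P_{\la+\mu}]\qquad(\la\notin\FF_p\mu),
\end{equation}
and the same holds with $\nu$ in place of $\mu$.

\smallskip
\emph{An invariant form.} Extend $c$ by zero to the other weight spaces of $P_0$, and put $P_0'=\sum_{\la\ne0}[P_\la,P_{-\la}]$. Then $\Pi$ does not kill $c(P_0')$. As $P_0$ is nilpotent, there is a longest product $D$ of adjoint operators of weight vectors of $P_0$ for which $\Pi$ does not kill $cD(P_0')$. The map $cD$ satisfies \ref{c1} and \ref{c2}, for a possibly different $\de$. So we may replace $c$ by $cD$ and assume that $\Pi$ kills $c\,[P_0,P_0']$.

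By \ref{c1}, for $\la\ne0$ there is a pairing $\ka\colon P_\la\times P_{-\la}\to k$ with
\[ \la'(c\,[v,w])=(\la\wedge\la')\,\ka(v,w)\qquad(\la'\in\Pi). \]
These pairings are symmetric, $P_0$--invariant, supported in total weight $\de$, and not all zero. If $\la_1+\la_2+\la_3=0$, the $\la_i$ span $\Pi$, and $x_i\in P_{\la_i}$, then applying $c$ to the Jacobi identity gives
\begin{equation}\label{co2}
\ka(x_1,[x_2,x_3])=\ka(x_2,[x_3,x_1])=\ka(x_3,[x_1,x_2]).
\end{equation}
Choose $\la$ with $\ka(P_\la,P_{-\la})\ne0$. After possibly exchanging $\mu$ and $\nu$, we have $\la\notin\FF_p\mu$. Then \eqref{co1} and \eqref{co2} show $\ka(P_\mu,P_{-\mu})\ne0$. For $(a,b)\in P_\la\times P_{-\la}$ and $(v,w)\in P_\mu\times P_{-\mu}$, equation \eqref{co2} also yields
\begin{equation}\label{co3}
\ka([[a,b],v],w)=\ka([b,v],[w,a])-\ka([a,v],[w,b])=\ka([[v,w],a],b).
\end{equation}

\smallskip
\emph{The contradiction.} The set $R=\{h\in P_0:\ka([h,P_\mu],P_{-\mu})=0\}$ is a $U$--stable ideal of $P_0$. None of its elements is invertible on $P_\mu$, so $\mu(c(R))=0$ by \ref{c2}. View $\ka$ and $\ka_h=\ka([h,\cdot],\cdot)$, $h\in P_0$, as linear forms on $P_\la\otimes P_{-\la}$. If all $\ka_h$ vanish on $\sum a_i\otimes b_i$, then $\sum[a_i,b_i]\in R$ by \eqref{co3}, and therefore $\sum\ka(a_i,b_i)=0$. It follows that $\ka=\ka_h$ for some $h$. Comparing weights, we may take $h\in L_0$. But then $1-\ad h$ is invertible on $P_\la$, which forces $\ka(P_\la,P_{-\la})=0$.
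\end{proof}

\begin{cor}\label{link}
Let $(G,U,L)$ be a nil triple and $\al\ne0$.
\begin{enumerate}[label={\rm(\alph*)}]
\item\label{la} If $L$ is $U$--simple and $\si(L_\al)\ne0$, some element of $L_\al$ belongs to a linked pair.
\item\label{lb} If $L$ is $U$--simple, then $L_0+[L(\al),L(\al)]$ is nil.
\item\label{lc} If $L$ is not solvable, it contains a linked pair.
\end{enumerate}
\end{cor}

\begin{proof}
\ref{la} The map $c=\si|_{L_\al}$ must violate \ref{cocycle}\ref{c1}. So $\mu(\si[v,w])\ne0$ for some $v\in L_\mu$, $w\in L_{\al-\mu}$, and $[v,w]$ is linked to $v$ by \eqref{star3}.

\ref{lb} For $a\in L_{i\al}$, $i\ne0$, the map $c(y)=\si[a,y]$ satisfies the assumptions of \ref{cocycle} on each $L_\de\subset L(\al)$, by \eqref{star4}. Hence $\si$ vanishes on all weight vectors of the subalgebra in question.

\ref{lc} The last term $P$ of the derived series of $L$ is perfect. Let $I$ be its quotient by a maximal $U$--stable ideal. The images of $U+P_p$, $U$ and $P$ in $\Der I$ form a nil triple to which \ref{la} applies. As $I$ is not nilpotent, it contains a linked pair, which we lift to $P$.
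\end{proof}

\begin{thm}\label{generic}
Let $S$ be a simple Lie algebra over $k$ and $U$ a maximal torus of $G=S_p$ for which $S^U$ is nil. Put $r=\dim U$. Then every torus $T$ of $G$ has dimension at most $r$, and $S^T$ is nil if $\dim T=r$.
\end{thm}

\begin{proof}
Let $\mathcal T$ be the set of maximal tori $T$ of dimension $r$ with $S^T$ nil. We first show, for $U\in\mathcal T$ and $0\ne\al\in\Gamma(U)$:
\begin{equation}\label{ge1}
\text{every maximal torus $T$ of $G(\al)=G^{\ker\al}$ belongs to $\mathcal T$.}
\end{equation}
The ideal $J=\ker\al+\n+S(\al)$ of $G(\al)$ is nil modulo $\ker\al$, and $G(\al)/J$ is a one-dimensional torus. So $\dim T=r$, and $T$ is maximal in $G$ because it contains $\ker\al$. Let $A=S_0+[S(\al),S(\al)]$. On $S(\al)/A$ the ideal $J$ acts nilpotently and $U$ has no zero weight. Hence $T$ has no zero weight there either. Thus $S^T\subset A$, which is nil by \ref{link}\ref{lb}.

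Let $Y=\{y\in G:\gen{y_s}\in\mathcal T\}$. Choose $y\in Y$ which is a smooth point of the Zariski closure $\overline Y$, and put $U=\gen{y_s}$. The function $x\mapsto\dim\gen{x_s}$ is lower semicontinuous, so \eqref{ge1} shows that $Y$ contains an open neighbourhood of $y$ in each $G(\al)$. These subspaces span $G$. Hence the tangent space of $\overline Y$ at $y$ is $G$, and $Y$ is dense. By semicontinuity $\dim\gen{x_s}\le r$ for all $x$. As every torus has the form $\gen{x_s}$, the first claim follows.

Let $\Omega\supset Y$ be the open set where $\dim\gen{x_s}=r$, and let $n=\dim G$. For $x\in\Omega$ the generator $x^{p^n}$ of $\gen{x_s}$ satisfies a separable monic $p$--polynomial of degree $p^r$, whose coefficients are regular on $\Omega$ (cf.~\cite{P2}). Hence the projection $e_x$ of $S$ onto $S^{\gen{x_s}}$ is a regular function of $x$. The equations $e_x(s)^{p^n}=0$, $s\in S$, hold on $Y$ and therefore on $\Omega$.
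\end{proof}

\section{Solvable maximal subalgebras and toral elements}\label{s3}

From now on $K$ is finite. We apply Weisfeiler's filtration \cite{We}, see \cite[\S2.4]{PS}, in order to produce toral elements and to exclude nil ideals in \S\ref{s4}.

\begin{prop}\label{weis}
Let $G$ be a restricted Lie $K$--algebra without non-zero solvable ideals. Let $M$ be a maximal restricted subalgebra which is solvable and has a non-zero nil ideal.
\begin{enumerate}[label={\rm(\alph*)}]
\item\label{wa} $M$ contains a non-zero toral element.
\item\label{wb} If $M$ contains a maximal torus $U$ of $G$, then $[G,G]^U$ is not nil.
\end{enumerate}
\end{prop}

\begin{proof}
Put $F_0=M$, let $F_{-1}/M$ be an irreducible submodule of $G/M$, and define
\[ F_{i+1}=\{x\in F_i:[x,F_{-1}]\subset F_i\},\qquad F_{-i-2}=F_{-i-1}+[F_{-i-1},F_{-1}] \]
for $i\ge0$. Let $\g=\bigoplus F_i/F_{i+1}$ be the associated graded Lie algebra. It is a restricted $M$--module, and $\g_{-1}$ is a faithful irreducible module for the solvable algebra $\g_0$. The nil ideal of $M$ lies in $F_1$. Since $F_{-1}$ generates the restricted algebra $G$, it cannot normalize $F_1$. So $[\g_1,\g_{-1}]$ is a non-zero ideal of $\g_0$, and $[[\g_1,\g_{-1}],\g_{-1}]=\g_{-1}$. The ideal generated by $\g_{-1}$ is therefore perfect, and $\g$ is not solvable.

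\ref{wa} Let $W$ be a non-abelian factor in a maximal chain of graded ideals of $\g$, and let $V$ be its component of highest degree. Then $V$ is an irreducible $\g_0$--module, and it generates $W$ under $\g_{<0}$. Hence $W=[W,W]$ is generated under $\g_{<0}$ by $[W,V]$. In the highest degree this gives $V=[W_0,V]$.

The $\g$--module $W$ is the quotient of the module induced from the $\g_{\ge0}$--module $V$ by its largest graded submodule not meeting $V$. So the action of the finite field $K'=\End_{\g_0}(V)$ extends to $W$ and commutes with $\g$. Thus $W$ is a Lie $K'$--algebra, and the image of $W_0$ in $\End(V)$ is a non-zero solvable $K'$--subalgebra normalized by $\g_0$. Let $A$ be the last non-zero term of its derived series. Some $a\in A$ is not nilpotent, because $V$ is irreducible. Since $a^p$ commutes with $\g_0$, it lies in $K'^\times$, and after scaling $a^p=1$. Therefore some $y\in M$ has the eigenvalue $1$ on $V$. Then $\gen y$ has a quotient spanned by a toral element, and \ref{rev}(e) applies.

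\ref{wb} Suppose that $[G,G]^U$ is nil. In $\Der\bar\g$ consider $G'=(\ad\bar\g)_p$, $L'=\ad[\bar\g,\bar\g]$ and the image $U'$ of $\bar U$. Homogeneous elements of non-zero degree are nilpotent, and the degree zero part of $[\g,\g]^U$ comes from $[G,G]^U$. So $L'^{U'}$ is nil. By \ref{rev}(a), $G'^{U'}$ is spanned by elements with semisimple part in $U'$, and its commutators lie in $L'^{U'}$. Hence $U'$ is maximal, and $(G',U',L')$ is a nil triple. By \ref{link}\ref{lc}, $L'$ has a linked pair. As $\si$ is linear and vanishes in non-zero degrees, the degree zero components of this pair are linked too. But $\g_0$ is solvable.
\end{proof}

\begin{thm}\label{toral}
A non-solvable restricted Lie algebra over a finite field contains a non-zero toral element.
\end{thm}

\begin{proof}
Let $G$ be a counterexample of least dimension $n$. All proper restricted subalgebras are solvable, and by \ref{rev}(e) there is no non-zero solvable ideal. If $x\ne0$ were $p$--nilpotent, a maximal restricted subalgebra containing its centralizer would have a non-zero nil ideal by \ref{local}, contrary to \ref{weis}\ref{wa}. So all elements of $G$ are semisimple. In every restricted subquotient, abelian ideals are then central. It follows that the proper restricted subalgebras of $G$ are tori.

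We conclude with Chevalley's theorem; for Lie algebras without nilpotent elements compare \cite{P1}. Let $\rho$ be the least multiplicity of the eigenvalue $0$ of $\ad z$, $z\in\bar G$. The coefficient of $X^\rho$ in $\det(X-\ad z)$ is a form of degree $n-\rho$, with $0<n-\rho<n$. It has a zero $0\ne x\in G$. The centralizer of $x$ is then a torus of dimension $d>\rho$. Over $k$ this torus is generated by one element, so $\dim\gen z\ge d$ on a dense open subset of $\bar G$. Since $z$ centralizes $\gen z$, we get $\rho\ge d$, a contradiction.
\end{proof}

In particular, every simple Lie algebra over $K$ has a non-trivial grading by $\mathbb Z/p\mathbb Z$. For the known simple Lie $\FF_2$--algebras of dimension at most $20$ this was found by computer in \cite{EM}.

\section{Small tori over finite fields}\label{s4}

This section is devoted to the proof of the following theorem. We will see that a minimal counterexample has no non-zero semisimple element in its derived algebra, and will then construct one.

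\begin{thm}\label{small}
Let $G$ be a restricted Lie algebra over a finite field and let $U$ be a small torus of $G$. If $[G,G]^U$ is nil, then $G$ is solvable.
\end{thm}

\subsection{Reduction to the simple case}\label{red}
Let $G$ be a counterexample of least cardinality. Let $P$ be the last term of its derived series and put $U_P=U\cap P_p$. Let $I$ be a $U$--simple quotient of $\bar P$, as in the proof of \ref{link}\ref{lc}. The values of $\si$ on $I$ come from $\bar U_P$, so a weight vanishing on $U_P$ cannot occur in a linked pair. By \ref{link}\ref{la}, $I^{U_P}$ acts nilpotently on $I$.

Choose a simple quotient $\bar P/J$ of $I$. The intersection of the Galois conjugates of $J$ defines a simple quotient $S$ of $P$, on which $S^{U_P}$ acts nilpotently. By \ref{add}, the image of $U_P$ in $S_p$ is small. So we may assume $G=S_p$. The centroid of $S$ is a finite field; $G$ is an algebra over it and maximal tori are subspaces. Taking this field as $K$, we may also assume that $\bar S$ is simple. Since $U$ is small, Theorem~\ref{generic} now shows:
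\begin{equation}\label{red1}
\text{all maximal tori $U$ of $G$ have the same dimension $r$, and $S^U$ is nil.}
\end{equation}
We keep this setting until the end of the section, and let $U$ denote any maximal torus. The results of \S\ref{s2} apply to $(\bar G,\bar U,\bar S)$.

\begin{lem}\label{nonil}
\begin{enumerate}[label={\rm(\alph*)},wide]
\item\label{na} Every proper restricted subalgebra $P$ with $P+S=G$ is solvable. In particular, this holds for $P=G^T$, where $T$ is a non-zero torus.
\item\label{nb} We have $G^U=U$ and $G=U\oplus S$, and $U$ normalizes no non-zero nil subalgebra. In particular, $S$ contains no non-zero semisimple element.
\end{enumerate}
\end{lem}

\begin{proof}
\ref{na} The maximal tori of $G^T$ are maximal in $G$. So $G^T$ is solvable, by \eqref{red1} and minimality. In general we may assume that $P$ is not nil. Let $T\ne0$ be a maximal torus of $P$, and let $U\supset T$. Since $G^T=P^T+S^T$, the quotient $G^T/(T+(S^T)_p)$ is nil, whence $U\subset T+(S^T)_p$. Lemma~\ref{top}, applied in $G^T/T$, gives $U=T$. Again $P$ is solvable by minimality.

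\ref{nb} Suppose that $G^U$ normalizes a nil subalgebra $Q\ne0$. A maximal restricted subalgebra containing the normalizer of $Q$ is solvable by \ref{na}, and has a non-zero nil ideal by \ref{local}. This contradicts \ref{weis}\ref{wb}. In particular $\n=0$, and all claims follow.
\end{proof}

We denote by $\chi\colon G\to U$ the projection along $S$. The map $y\mapsto\chi(y^p)$ is $p$--semilinear. Because $G=S_p$, the values of $\si$ span $\bar U$. Applying \ref{nonil}\ref{nb} to the span of the $p$--nilpotent weight vectors, which is Galois stable, we get:
\begin{equation}\label{abel}
\begin{minipage}{.8\textwidth}
if $E\subset S$ is a $U$--stable abelian subalgebra, then $\si(x)\ne0$ for every non-zero weight vector $x\in\bar E$.
\end{minipage}
\end{equation}

\subsection{The centralizer of a toral element}\label{cent}
Let $t\ne0$ be a toral element of $G$, which exists by \ref{toral}. Let $G_i$, $i\in\FF_p$, be its eigenspaces. Then $M=G_0$ is solvable; we put $S^t=S\cap M$. From now on $U$ contains $t$. We claim that
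\begin{equation}\label{cent1}
\text{$S^t\ne0$ and the centre of $M$ is $Kt$.}
\end{equation}
A linked pair of $\bar S$ cannot lie in $\bar M$. So there is a $v\in\bar S_\mu$ with $\si(v)\ne0$ and $\mu(t)\ne0$. If $\nu$ is a weight of $\bar S$ with $\nu(\si v)\ne0$, all $\nu+j\mu$ are weights. One of them kills $t$, and thus kills any central $z\in M$ (note that $z\in G^U=U$). Hence $\nu$ kills $z-\mu(z)\mu(t)^{-1}t$. These $\bar S_\nu$ generate $\bar S$, which proves \eqref{cent1}. By \ref{local}, \ref{nonil} and \eqref{cent1}, $M$ is a maximal restricted subalgebra.

Let $N$ be the largest nilpotent ideal of $M$. It is restricted and contains its centralizer in $M$. Its maximal torus is central in $N$, hence in $M$. So $N=Kt\oplus(N\cap S)$, and we can write
\[ y_s=\eps(y)\,t\qquad(y\in\bar N). \]
The function $\eps$ is linear on abelian subalgebras. We fix a minimal ideal $B$ of $M$ in $S^t$. Then $[N,B]=0$, and $x^p=\eps(x)^pt$ for $x\in\bar B$. By \eqref{abel}, $\eps$ does not vanish on any non-zero weight vector of $\bar B$.

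\subsection{Moving a subtorus}\label{move}
Let $Z\subset U$ be a subtorus not contained in $Kt$. It does not centralize $N$. Let $N_j$ be the first term of the upper central series of $N$ not centralized by $Z$, and put $E=[Z,N_j]$. This is a $U$--stable subspace of $N\cap S$ with $E=[Z,E]$. The ideal $N_{j-1}$ contains $[E,N]$. It is centralized by $Z$, and therefore by $E$. For $e\in E$ we have $[Z,e^p]\subset N_{j-1}$, whence $[Z,e^p]=0$. Thus $t$, $[E,E]$ and all $e^p$ generate an abelian restricted subalgebra $C\subset N$ which commutes with $Z+E$.

Define $d=1$ if $[E,E]=0$, and $d=2$ otherwise. By \eqref{abel}:
\begin{itemize}
\item if $d=1$, then $\eps$ is non-zero on every non-zero weight vector of $\bar E$;
\item if $d=2$, the $Z$--invariant form $\omega(\xi,\xi')=\eps([\xi,\xi'])$ on $E$ is non-zero.
\end{itemize}
For $a\in Z$ and $\xi\in E$, Jacobson's formula gives
\begin{equation}\label{move1}
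(a+[\xi,a])^p=a^p+[\xi,a^p]+Q_a(\xi).
\end{equation}
Here $Q_a\colon E\to C$ is the sum of an additive map and a $K$--quadratic map, and $Q_a(\xi)=[\xi,a]^p$ if $d=1$. The polar form of $Q_a$ is $[\xi',[\xi,a^p]]$. To see this, differentiate \eqref{move1}, using that the derivative of the $p$--map at $y$ in the direction $[\xi',y]$ is $[\xi',y^p]$.

\begin{lem}\label{split}
If $M/Kt$ has a non-zero toral element, then $r=2$.
\end{lem}

\begin{proof}
Choose $u\in M\setminus Kt$ with $u^p=u+at$, $a\in K$. We apply \ref{move} to the torus $Z=Ku+Kt$. The eigenvalues of $u$ on $E$ lie in $\FF_p^\times$. The function $\eps\circ Q_u$ takes all values in $K$. Indeed, if $\eps(\xi)\ne0$ for some eigenvector $\xi$, it does so on $K\xi$. Otherwise $d=2$, and it does so on $\xi+K\xi'$ for eigenvectors with $\omega(\xi,\xi')\ne0$. Hence there is a $y=u+[\xi,u]$ for which $y^p-y$ is $p$--nilpotent. Then $y_s$ is toral, and $T=Kt+Ky_s$ has dimension $2$.

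Let $U\supset T$, and let $\ga$ be a weight killing $T$. Any plane of $\Gamma(U)$ through $\ga$ kills a non-zero toral element of $T$. So $\ga$ occurs in no linked pair, by \ref{nonil}\ref{na}. By \ref{link}\ref{la} the algebra $S^T$ is nil, hence zero.

Now let $x\in\bar S$ be a weight vector, and let $t'\ne0$ be a toral element of $T$ centralizing it. The $T$--weights of $\bar S^{t'}$ are non-zero and lie on one line, so $\ad x$ is nilpotent on $\bar S^{t'}$. Thus $\si(x)$ is central in $\bar U+\bar S^{t'}$, and $\si(x)\in kt'$ by \eqref{cent1}. As the values of $\si$ span $\bar U$, we get $U=T$.
\end{proof}

\subsection{The case $r>2$}\label{big}
Since $\bar S$ has a linked pair, $r\ge2$. \emph{In {\rm\ref{span}--\ref{rigid}} we assume $r>2$.} Call a torus \emph{anisotropic} if it has no non-zero toral element. This passes to quotients by \ref{rev}(e). By \ref{split}, every torus $T$ containing $t$ decomposes uniquely as
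\[ T=Kt\oplus T\an \]
with $T\an$ anisotropic. Indeed, for $q=|K|$ the map $x\mapsto x^q-x$ is linear on a torus, and its kernel is spanned by toral elements; take its Fitting decomposition.

The next lemma replaces a density argument which is not available over a small field.

\begin{lem}\label{span}
Let $Z$ be a minimal non-zero subtorus of $U\an$, and let $i\ne0$. Then $G_i$ is the sum of the spaces $G_i^{Z'}$, where $Z'$ runs through the non-zero anisotropic tori of $Z+N$.
\end{lem}

\begin{proof}
We use $E$, $C$ and $d$ from \ref{move}, and regard functions on $E$ as reduced polynomials over $\FF_p$. They are filtered by degree, with associated graded ring $A=\FF_p[X_1,X_2,\dots]/(X_1^p,X_2^p,\dots)$.

Let $0\ne z\in Z$, $z_j=z^{p^j}$ and $m=\dim Z$. Let $\pi$ be the monic $p$--polynomial of degree $p^m$ with $\pi(z)=0$; it is separable. If $c\in C$ and $\pi(c)=0$, then $\gen c\subset Kt$ is a quotient of $Z$, so $c=0$. Thus $\pi$ is an additive bijection of $C$. By \eqref{move1}, $\pi(z+[\xi,z])\in C$. Hence
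\[ y(\xi)=z+[\xi,z]-(\pi|_C)^{-1}\big(\pi(z+[\xi,z])\big) \]
is killed by $\pi$ and generates a non-zero anisotropic torus $Z_\xi$. Moreover,
\[ y(\xi)^{p^j}=z_j+[\xi,z_j]+c_j(\xi),\qquad c_{j+1}=c_j^p+Q_{z_j}, \]
with functions $c_j\colon E\to C$ of degree at most $d$. The operator
\[ e(\xi)=\big(\pi(X)/X\big)\big(\ad y(\xi)\big)\in\End(G_i) \]
has its image in $G_i^{Z_\xi}$. The coefficients of the polynomial $e$ are linear combinations of its values. So it suffices to find an invertible coefficient.

Let $T_j$ be the part of degree $d$ of $y(\xi)^{p^j}$. Its coefficients lie in $E+C$ if $d=1$, and in $C$ if $d=2$. In both cases they generate a commutative local subalgebra of $\End(G_i)$, with residue map $\ad x\mapsto i\eps(x)$. Since $X^{p^l-1}=\prod_{j<l}(X^{p^j})^{p-1}$, the part of $e$ of degree $dm(p-1)$ is $\prod_{j<m}(\ad T_j)^{p-1}$. Putting $r_j=\eps(T_j)\in K\otimes A$, we are reduced to showing
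\begin{equation}\label{span1}
\textstyle\prod_{j<m}r_j^{p-1}\ne0.
\end{equation}

Let $s_j$ be the linear form $\eps([\xi,z_{j+1}])$ if $d=1$, and the quadratic part of $\eps\circ Q_{z_j}$ if $d=2$. We claim that $\prod_{j<m}s_j^{p-1}\ne0$ in $k[\bar E]$ modulo the $p$th powers of linear forms. By minimality of $Z$, any non-empty Galois stable set of non-zero weights spans $\Gamma(Z)$. So there are a basis $b_1,\dots,b_m$ of $\Gamma(Z)$ and vectors $\xi_l\in\bar E$ of weight $b_l$ with the following property: $\eps(\xi_l)=1$ if $d=1$, and $\omega(\xi_l,\xi_l')=1$ for some $\xi'_l$ of weight $-b_l$ if $d=2$. On $\sum x_l\xi_l$, respectively $\sum(x_l\xi_l+x'_l\xi'_l)$, the form $s_j$ is
\[ \pm\textstyle\sum_lb_l(z_{j+1})\,x_l,\quad\text{respectively}\quad\pm\sum_lb_l(z_{j+1})\,x_lx'_l, \]
modulo $p$th powers. The matrix $(b_l(z_{j+1}))$ is invertible, and the claim follows.

Let $f=[K:\FF_p]$. The ring $k\otimes A$ is a tensor product of $f$ truncated polynomial rings, one for each embedding $K\to k$. The conjugates of $s_j$ lie in the corresponding factors. By the claim, the $mf$ coordinates over $\FF_p$ of $s_0,\dots,s_{m-1}$ therefore freely generate a truncated polynomial subring of $A$. Now $s_j=r_{j+1}-\varphi(r_j)$, where $\varphi$ is the Frobenius of $K$, and $r_m$ is a $K$--linear combination of $r_0,\dots,r_{m-1}$. So these $mf$ coordinates lie in the span of the $mf$ coordinates of $r_0,\dots,r_{m-1}$. The latter are then free generators of the same subring, which proves \eqref{span1}.
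\end{proof}

\begin{lem}\label{aniso}
Let $Z\subset M$ be a non-zero anisotropic torus.
\begin{enumerate}[label={\rm(\alph*)}]
\item\label{aa} $B^Z=0$. Hence the weights of $\bar B$ span $\Gamma_0=\{\ga\in\Gamma(U):\ga(t)=0\}$.
\item\label{ab} $S^{Z+Kt}=0$.
\item\label{ac} $S^t\subset N$, and $U\an$ has no subtori other than $0$ and $U\an$.
\end{enumerate}
\end{lem}

\begin{proof}
\ref{aa} We may take $Z$ minimal and $U\supset Z$. Suppose $0\ne x\in\bar B_\al$ with $\al(Z)=0$. By \ref{link}\ref{la}, an element of $\bar S_\al\subset\bar M$ is linked to a weight vector, necessarily in some $\bar G_i$ with $i\ne0$. So the semilinear form $v\mapsto\al(\chi(v^p))$ is non-zero on $\bar G_i$. By \ref{span} it is non-zero on some $\bar G_i^{Z'}$.

A maximal torus $U'\supset Z'$ of $U+N$ has dimension $r$, so it is maximal in $G$. Choose a $U'$--weight vector $v\in\bar G_i^{Z'}$ with $\al(\chi(v^p))\ne0$. The algebra $U+N$ acts on $x$ through $\al\circ\chi$, and $v^p\in\bar U'$. Thus $x$ and $v$ are linked with respect to $U'$. Both lie in the solvable algebra $\bar G^{Z'}$, a contradiction. For the second claim, apply the first to the common kernel in $U\an$ of the weights of $\bar B$.

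\ref{ab} The weight vectors of $\bar B$ act invertibly on $\bar G_i$, $i\ne0$. By \ref{aa}, if $G_i\ne0$, then every $\mu$ with $\mu(t)=i$ is a weight, and $G_i^Z$ generates the $B$--module $G_i$. For $x\in B$, $v\in G_i$ and $w\in G_{-i}$ we have $[[x,v],w]+[v,[x,w]]\in B$. Hence, by \eqref{genr},
\[ S^t=\textstyle\sum_{i\ne0}[G_i,G_{-i}]=B+\sum_{i\ne0}[G_i^Z,G_{-i}]. \]
So $H=S^{Z+Kt}$ equals $\sum_{i\ne0}[G_i^Z,G_{-i}^Z]$. If $t\in H_p$, then $H+\sum_{i\ne0}G_i^Z$ is a non-zero perfect subalgebra of $G^Z$, which is impossible. Thus, for every $Z$,
\begin{equation}\label{an1}
H_p\cap Kt=0.
\end{equation}

Assume $H\ne0$. By \ref{nonil}\ref{nb}, some $h\in H$ is not $p$--nilpotent. As $\gen h$ embeds in $M/Kt$, it has no non-zero toral element. So $h=y^p-y$ for some $y\in\gen h$, and $\ad y$ is invertible on $B$ by \ref{aa}. For $x\in B$, the automorphism $\phi=1+\ad x$ of the Lie algebra $M$ satisfies
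\[ \phi(a)^p=\phi(a^p)+\eps([x,a])^p\,t\qquad(a\in M). \]
Hence $\phi(Z)+Kt$ is a torus, and \eqref{an1} holds for its centralizer $\phi(H)$ in $S$. Also $y'=\phi(y)+ct\in\phi(H)_p$ for some $c\in K$. Since
\[ y'^p-y'=\phi(h)+\big(\eps([x,y])^p+c^p-c\big)t, \]
we get $\eps([x,y])^p=c-c^p$. As $x$ varies, the left side takes all values in $K$. But $c\mapsto c-c^p$ is not surjective.

\ref{ac} A non-zero $y\in S^t$ centralizes $T=\gen{y_s}+Kt$, so $T\an=0$ by \ref{ab}. Hence $S^t$ is a nilpotent ideal of $M$. Suppose $0\ne Z\subsetneq U\an$, and let $\ga\ne0$ kill $Z+Kt$. Then $\ga(\si v)\ne0$ for some $v\in\bar S_\mu$, and $\mu(t)\ne0$ because $S^t\subset N$. As $\ga+\mu$ is a weight of $\bar S$, so is $\ga+\mu+(p-1)\mu=\ga$. This contradicts \ref{ab}.
\end{proof}

After multiplying $t$ by an element of $\FF_p^\times$, we may assume $G_1\ne0$.

\begin{lem}\label{rigid}
Let $\mu(t)=1$. Then $\si(\bar S_\mu)\ne0$. If $v\in\bar S_\mu$, and if $x\in\bar B_\al$ satisfies $x^p=t$, then $\si[x,v]\equiv\si(v)$ modulo $kt$.
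\end{lem}

\begin{proof}
The subalgebra generated by $G_1$ is normalized by $M$ and $G_1$. As $M$ is maximal, it is an ideal and so equals $S$. Hence $S^t=[G_1,G_{-1}]$. Let $\theta$ be a weight of $\bar B$. Define a linear form $\ell$ on $\bar S$ by $\ell(y)^p=\theta(\chi(y^p))$; on weight vectors $\ell=\theta\circ\si$. By \eqref{star3},
\begin{equation}\label{ri1}
\eps([v,w])=\ell(v)\,\ell(w)\qquad(v\in\bar S_\mu,\ w\in\bar S_{\theta-\mu}).
\end{equation}
Since $\eps(\bar B_\theta)\ne0$, this pairing is non-zero for some $\mu$. Now $B$ centralizes $S^t\subset N$, so $[[b,v],w]=-[v,[b,w]]$ for $b\in\bar B$, $v\in\bar G_1$, $w\in\bar G_{-1}$. By \ref{aniso}\ref{aa}, the pairing is then non-zero for all $\mu$ with $\mu(t)=1$. This proves the first claim.

As the $\theta$ span $\Gamma_0$, it remains to show $\ell([x,v])=\ell(v)$. For $\theta\in\FF_p\al$ this is \eqref{star1}. Otherwise choose a toral $u\in\bar U$ with $\al(u)=1$ and $\theta(u)=0$. By linearity we may assume $\ell(v)\ne0$. Pick $w\in\bar S_{\theta-\mu}$ with $\ell(w)\ne0$. Let $V$ and $V'$ be the $p$--dimensional spaces generated by $v$ and $w$ under $\ad x$. Applying $\eps$ to the $\theta$--component of the bracket gives a perfect pairing $V\times V'\to k$, which is invariant under $u$ and $x$.

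For $c\in k$, the characteristic polynomial of $u+cx$ on $V$ is $\la^p-\la-c^p$. Its roots are simple. So each eigenvector $a\in V$ pairs non-trivially with an eigenvector $a'\in V'$, and $[a,a']\in\bar S_\theta$. The space $U'=\ker\al+k(u+cx)$ is a torus of dimension $r$, and it acts on $\bar S^t$ through $\chi$. Hence $\bar S^{U'}=0$, and \eqref{star3} for $U'$ gives $\ell(a)\ell(a')=\eps([a,a'])\ne0$.

Let $\ell_0$ be the linear form on $V$ which is $1$ on all $(\ad x)^jv$. Its kernel is $(\ad x-1)V$. It contains no eigenvector of $u+cx$, because $u$ lowers any positive $(\ad x-1)$--adic order by exactly one. Thus $\ell(a)/\ell_0(a)$ is a regular function without zeros on the curve $\la^p-\la=c^p$. This curve is an affine line with coordinate $\la-c$, so the function is constant. For $c=0$ both $v$ and $[x,v]$ are eigenvectors, whence $\ell([x,v])=\ell(v)$.
\end{proof}

\begin{lem}\label{two}
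We have $r=2$.
\end{lem}

\begin{proof}
Assume $r>2$. The weight $\be$ with $\be(t)=1$ and $\be(U\an)=0$ is defined over $K$. By \ref{rigid} there is a $v\in S$ of weight $\be$ with $0\ne v^p\in U\an$. Choose $g\in U\an$ with $g-g^p=v^p$. By \ref{aniso}\ref{ac} the line $Kg$ is not a subtorus, so $v^p\notin Kt+Kg$. Let $\ga$ be a linear form on $U$ which kills $t$ and $g$ but not $v^p$, and put $\psi(y)=\ga(\chi(y^p))$.

For $j\in\FF_p$ the element $t_j=t+j(v+g)$ is toral. By \ref{aniso}\ref{ac} and \ref{cent}, applied to $t_j$, the $p$th powers of the elements of $\bar S^{t_j}$ lie in $kt_j+\bar S$. Hence $\psi$ vanishes on every $\bar S^{t_j}$.

Choose $x\in\bar B_\al$ with $x^p=t$ and $\al(v^p)\ne0$. The space $V$ generated by $x$ under $\ad v$ is free of rank one over the algebra $R=k[\ad v|_V]\cong k[X]/(X^p)$. We have $[t,\rho x]=(D\rho)x$ for $\rho\in R$, where $D$ is the derivation of $R$ fixing the unit $\ad v$. The element $v+g$ acts on $V$ as $m=\ad v+\al(g)$, which is a unit because $m-m^p=\ad v$.

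Since $[t_1,v]=v$, all elements of $\FF_p$ are eigenvalues of $t_1$ on $V$. So $D\rho=-m\rho$ for some $\rho\ne0$. The ideal $\rho R$ is $D$--stable, hence $\rho$ is a unit. Then $D\rho$ is a unit as well, which implies that $\rho$ generates the algebra $R$. The vectors $\rho^jx\in\bar S^{t_j}$, $0\le j<p$, therefore span $V$, and $\psi(V)=0$. But $\psi([x,v])=\psi(v)\ne0$ by \ref{rigid}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{small}}
Since $r=2$, we have $\bar S^t=\bar S(\al)$ for a weight $\al$ of $\bar B$. By \ref{link}\ref{lb} and \ref{nonil}\ref{nb}, the ideal $S^t$ of $M$ is abelian. So $b^p\in Kt$ for all $b\in S^t$, by \eqref{cent1}.

By \ref{link}\ref{la} there is a $v\in\bar S_\mu$ with $\al(\si v)\ne0$, and after rescaling $t$ we have $\mu(t)=1$. For $0\ne x\in\bar B_\al$ we also have $\al(\si[x,v])\ne0$, by \eqref{star1}. Thus $v^p$ and $[x,v]^p$ span the distinct lines $\ker\mu$ and $\ker(\mu+\al)$. It follows that the semilinear map $G_1\to U$, $f\mapsto\chi(f^p)$, is surjective.

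Choose $f\in G_1$ with $b=f^p+t\in S$. Then $f\ne0$ and $b\in S^t$. The element $f^{p^2}=b^p-t$ lies in $Kt$ and commutes with $f$, so it is zero. Consequently
\[ (t+f+f^p)^p=(t+f)^p+f^{p^2}=t+f+f^p. \]
Hence $t+f+f^p=f+b$ is a non-zero toral element of $S$. This contradicts \ref{nonil}\ref{nb}. \qed

\section{Existence of Cartan subalgebras}\label{s5}

We now apply Theorem~\ref{small}. Recall that every Lie algebra $L$ in characteristic $p$ has a finite-dimensional $p$--envelope, i.e., it lies in a restricted Lie algebra $G$ with $G=L_p$ \cite[Ch.~2]{SF}.

\begin{thm}\label{main}
Let $L$ be a Lie algebra over a finite field, let $G$ be a finite-dimensional $p$--envelope of $L$, and let $U$ be a small torus of $G$. Then $L^T$ is a Cartan subalgebra of $L$ for some subtorus $T\subset U$.
\end{thm}

\begin{proof}
Starting with $T_0=0$, we define recursively
\[ M_j=L^{T_j},\quad U_j=U\cap(M_j)_p,\quad H_j=M_j^{U_j},\quad T_{j+1}=U\cap(H_j)_p. \]
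All of these are normalized by $U$. By \ref{rev}(d), $U_j$ is a maximal torus of $(M_j)_p$. So $H_j$ is nilpotent, and $T_{j+1}$ is the central maximal torus of $(H_j)_p$. In particular $H_j\subset M_{j+1}$. If $T_j\subset T_{j+1}$, then $U_{j+1}\subset U_j$, whence $H_j\subset H_{j+1}$ and $T_{j+1}\subset T_{j+2}$. Thus the $T_j$ increase, and $T:=T_j=T_{j+1}$ for some $j$.

In $G^T/T$, the image of $M_j$ contains the derived algebra, and the image of $H_j\supset M_j^U$ is nil. By \ref{add} and \ref{small}, the algebra $G^T/T$ is solvable. Lemma~\ref{top}, applied to the images of $M_j$ and $U_j$, now gives $U_j=T$. Therefore $L^T=H_j$ is nilpotent.

Finally, let $y\in L$ normalize $L^T$. Since $T\subset(L^T)_p$, we have $[T,y]\subset L^T$, and so $y\in L^T$.
\end{proof}

Together with the classical case of an infinite field \cite{Ba}, this gives:

\begin{cor}\label{all}
Every finite-dimensional Lie algebra over an arbitrary field has a Cartan subalgebra.
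\end{cor}

\begin{example}
Theorems~\ref{small} and \ref{main} fail for arbitrary maximal tori. Equip the $\FF_2$--space $\FF_8$ with its trace form, and let $S$ be the three-dimensional simple Lie algebra of alternating operators. Then $S_p$ consists of the symmetric operators of trace zero. The multiplications by elements of trace zero form a two-dimensional maximal torus $U$ with $S^U=0$. The Galois group permutes the three weights of $\bar S$ transitively. So $S$ is an irreducible $U$--module, and $U$ normalizes no Cartan subalgebra.
\end{example}

\begin{thebibliography}{GIR}

\bibitem[Ba]{Ba} D.~W.~Barnes, \emph{On Cartan subalgebras of Lie algebras}, Math. Z. \textbf{101} (1967), 350--355; correction, \textbf{111} (1969), 168.

\bibitem[DS]{DS} F.~Durante and S.~Siciliano, \emph{On the existence of Cartan subalgebras over finite fields}, arXiv:2612.35936.

\bibitem[EM]{EM} B.~Eick and T.~Moede, \emph{Computing subalgebras and $\mathbb Z_2$-gradings of simple Lie algebras over finite fields}, Commun. Math. \textbf{30} (2022), no.~2, 37--50.

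\bibitem[GIR]{GIR} W.~de Graaf, G.~Ivanyos and L.~R\'onyai, \emph{Computing Cartan subalgebras of Lie algebras}, Appl. Algebra Engrg. Comm. Comput. \textbf{7} (1996), 339--349.

\bibitem[P1]{P1} A.~A.~Premet, \emph{On Cartan subalgebras of Lie $p$-algebras}, Math. USSR-Izv. \textbf{29} (1987), 145--157.

\bibitem[P2]{P2} A.~A.~Premet, \emph{Regular Cartan subalgebras and nilpotent elements in restricted Lie algebras}, Math. USSR-Sb. \textbf{66} (1990), 555--570.

\bibitem[PS]{PS} A.~Premet and H.~Strade, \emph{Classification of finite dimensional simple Lie algebras in prime characteristics}, Contemp. Math. \textbf{413} (2006), 185--214.

\bibitem[Si]{Si} S.~Siciliano, \emph{On the Cartan subalgebras of Lie algebras over small fields}, J. Lie Theory \textbf{13} (2003), 511--518.

\bibitem[SF]{SF} H.~Strade and R.~Farnsteiner, \emph{Modular Lie algebras and their representations}, Marcel Dekker, New York, 1988.

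\bibitem[We]{We} B.~Weisfeiler, \emph{Infinite-dimensional filtered Lie algebras and their connection with graded Lie algebras}, Funct. Anal. Appl. \textbf{2} (1968), 88--89.

\bibitem[Wi]{Wi} R.~L.~Wilson, \emph{Cartan subalgebras and tori in prime characteristic}, Proc. Amer. Math. Soc. \textbf{53} (1975), 325--327.

\bibitem[W1]{W1} D.~J.~Winter, \emph{On the toral structure of Lie $p$-algebras}, Acta Math. \textbf{123} (1969), 69--81.

\bibitem[W2]{W2} D.~J.~Winter, \emph{Abstract Lie algebras}, MIT Press, Cambridge, Mass., 1972.

\end{thebibliography}

\end{document}
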